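\documentclass{article}

\usepackage{amsthm}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[english]{babel}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\m}{\mathcal}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\simc}{\mathrm{sc}}
\newcommand{\Et}{\text{\'Et}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
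\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\bir}{bir}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{Birational Homotopy Obstructions of Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be an arbitrary field of characteristic $0$ and let $X$ be a homogeneous space of a connected linear algebraic group $G$ over $K$. The \'etale homotopy obstruction of the generic point of $X$ is the obstruction to splitting the surjection of absolute Galois groups
\[
\Gamma_{K(X)}\to \Gamma_K .
\]
We prove that it is the only obstruction to a rational point when $G$ is of classical type. For every $G$, its vanishing gives a point over an extension of odd degree, and a zero-cycle of degree one if $X$ is projective.

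For the sphere $a_0x_0^2+\cdots+a_nx_n^2=1$, a single explicit open subset already gives a complete obstruction.
\end{abstract}

\tableofcontents

\section{Introduction}

A conic $ax^2+by^2=1$ has a rational point exactly when the symbol $[a]\cup[b]$ vanishes. Thus, over any field of characteristic $\ne 2$, the solvability of this equation is a question about the absolute Galois group.

The relative \'etale homotopy type of Harpaz and Schlank \cite{HS}, and of Barnea and Schlank \cite{BS}, attaches obstructions of this kind to every variety. Arad, Carmeli and Schlank \cite{ACS} computed the first mod $2$ obstruction of the arithmetic sphere $\sum a_ix_i^2=1$ and found the symbol $[a_0]\cup\cdots\cup[a_n]$. One would like to know whether the theory also has a converse, as it does for conics. Taken literally it does not: there are $2$-dimensional spheres over $\CC(s,t)$ with no rational point, and all their obstruction classes vanish (Remark \ref{rem:local}). J.~Schmidt \cite{Schmidt} found a similar failure for Severi--Brauer varieties.

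The obstruction becomes stronger when a variety is replaced by its Zariski open subsets, an idea studied over number fields by Corwin and Schlank \cite{CS}. In the limit we reach the generic point. A homotopy fixed point is then a \emph{birational section}, that is, a continuous splitting of
\begin{equation}\label{eq:seq}
1\to \Gamma_{\Kb(X)}\to \Gamma_{K(X)}\to \Gamma_K\to 1 .
\end{equation}

Over $p$-adic fields birational sections come from rational points, by Koenigsmann \cite{Koe} and Stix \cite{Stix}. Bresciani \cite{Bre} and Pop \cite{Pop} treat curves over other fields, assuming that the section also lifts over $K(t)$. For homogeneous spaces, Borovoi, Colliot-Th\'el\`ene and Skorobogatov \cite{BCS} studied the related elementary obstruction over local, global and certain two-dimensional fields. Over an arbitrary field, the earlier results known to us concern objects that Galois cohomology is already known to classify. A Severi--Brauer variety with a birational section is split (see the introduction of \cite{Schmidt}), and the Witt ring is governed by a small quotient of $\Gamma_K$, by Min\'a\v{c} and Spira \cite{MS}.

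In this paper we treat homogeneous spaces of all linear algebraic groups, with arbitrary stabilizers, over all fields of characteristic $0$. In the following three theorems $K$ is such a field, $G$ is a connected linear algebraic group over $K$, and $X$ is a homogeneous space of $G$. Groups of trialitarian type $D_4$ are not counted as classical.

\begin{maintheorem}\label{thmA}
Suppose that every simple factor of $G$ is classical, or of type $G_2$, or quasi-split and not of type $E_8$. Then $X$ has a rational point if and only if it has a birational section.
\end{maintheorem}

For the remaining groups we obtain zero-cycles. Let $\ind(X)$ be the greatest common divisor of the degrees of the closed points of $X$. Let $\bir(X)$ be the greatest common divisor of the indices of those open subgroups of $\Gamma_K$ over which \eqref{eq:seq} splits.

\begin{maintheorem}\label{thmB}
Let $G$ be arbitrary and suppose that $X$ is projective. Then $\ind(X)=\bir(X)$. In particular, a twisted flag variety with a birational section has a zero-cycle of degree one.
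\end{maintheorem}

\begin{maintheorem}\label{thmC}
Let $G$ and $X$ be arbitrary. Then $\ind(X)$ and $\bir(X)$ have the same $p$-adic valuation for every prime $p\ne 3,5$, and also for $p=5$ if $G$ has no factor of type $E_8$. In particular, a homogeneous space with a birational section has a point over an extension of odd degree.
\end{maintheorem}

The main case of Theorem \ref{thmC} is $p=2$. It includes torsors under anisotropic groups of types $E_7$ and $E_8$, and its proof uses neither cohomological invariants nor the classification of simple groups. We do not know whether the primes $3$ and $5$ are true exceptions, nor whether Theorem \ref{thmA} holds for all $G$. On the other hand, all three statements fail for del Pezzo surfaces (Remark \ref{rem:hom}).

\subsection{Motivation and Outline of the Proof}

\subsubsection{From Sections to Field Extensions}
The image of a birational section has a fixed field $L$ containing $K(X)$. So $X$ has an $L$-point, and $\Gamma_L\to\Gamma_K$ is an isomorphism. Our task is to bring the point down from $L$ to $K$.

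Since the two fields have the same \'etale homotopy type, they have the same torsors under finite groups and under tori. Using maximal tori, one deduces that every torsor over $L$, under any linear algebraic group, comes from $K$. The difficulty is uniqueness. We have to show that two torsors which become isomorphic over $L$ were already isomorphic over $K$.

\subsubsection{Chain Equivalence and Dihedral Groups}
For quadratic forms this follows from Witt's chain equivalence theorem, which connects any two diagonalizations by steps that change only two coefficients. Each step is a relation between symbols, so it can be repeated over $K$.

The geometry behind Witt's theorem is that two reflections generate a dihedral group. The same is true for any two involutions in any group, a fact used constantly in finite group theory. In an algebraic group the closure of a dihedral group is, up to a harmless unipotent part, a finite extension of a torus. Such a subgroup has no moduli, so it descends to $K$. This reduces the uniqueness problem for a group to the same problem for centralizers of involutions. If $\Gamma_K$ is a pro-$2$ group then rational involutions always exist, and we conclude by induction on the dimension.

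\subsection{Organization of the Paper}

Section \ref{sec:generic} translates birational sections into field extensions. In Section \ref{sec:descent} we descend objects of gerbes along these extensions, and reduce the problem to torsors under simply connected groups. Section \ref{sec:torsors} contains the argument with involutions and its consequences. Section \ref{sec:flags} treats flag varieties of exceptional groups at the primes $3$ and $5$. In Section \ref{sec:obstructions} we prove the main theorems, make the case of spheres explicit, and discuss the hypotheses.

\section{The Homotopy Type of the Generic Point}
\label{sec:generic}

Except in Subsection \ref{subsec:spheres}, the field $K$ has characteristic $0$. Varieties are smooth and geometrically integral. Algebraic groups are linear and may be disconnected. A \emph{homogeneous space} of $G$ is a nonempty smooth $K$-scheme $X$ of finite type with a right action of $G$, such that $G(\Kb)$ is transitive on $X(\Kb)$.

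A field is \emph{$p$-special} if its absolute Galois group is a pro-$p$ group. We write $K_p$ for the fixed field of a Sylow pro-$p$ subgroup of $\Gamma_K$. A variety has a $K_p$-point if and only if it has a closed point of degree prime to $p$.

\subsection{Birational Sections}

The \'etale topos of a field is the classifying topos of its absolute Galois group. Hence a global section of the relative \'etale homotopy type of $\spec K(X)\to\spec K$ amounts to a splitting of \eqref{eq:seq}. We work with the splittings directly. Note that a splitting over a closed subgroup $\Gamma_{K'}\subseteq\Gamma_K$ is a birational section of $X_{K'}$.

\begin{definition}
A field extension $L/K$ is a \emph{Galois equivalence} if the restriction map $\Gamma_L\to\Gamma_K$ is an isomorphism.
\end{definition}

The following standard lemma is also the starting point of \cite{Koe}.

\begin{lemma}\label{lem:section}
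Let $X$ be a variety over $K$.
\begin{enumerate}
\item If $X(K)\ne\emptyset$ then $X$ has a birational section.
\item If $X$ has a birational section then $X(L)\neq\emptyset$ for some Galois equivalence $L/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Local parameters at a rational point embed $K(X)$ in $K((t_1))\cdots((t_d))$. Adjoin compatible roots of all orders of the $t_i$. The resulting field $\Omega$ is henselian, with residue field $K$ and divisible value group. Thus $\Gamma_K\cong\Gamma_\Omega\to\Gamma_{K(X)}$ is a section. For the second claim, take for $L$ the fixed field of the image of the section. The inclusion $K(X)\subseteq L$ is an $L$-point of $X$.
\end{proof}

\subsection{Galois Equivalences}

From here to the end of Section \ref{sec:flags} we fix a Galois equivalence $L/K$, and identify $\Gamma_L$ with $\Gamma_K$. The field $K$ is algebraically closed in $L$, and $\Lb=L\otimes_K\Kb$. For every algebraic extension $K'/K$, the ring $L'=L\otimes_KK'$ is a field and $L'/K'$ is again a Galois equivalence. Every algebraic extension of $L$ has this form.

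\begin{lemma}\label{lem:mult}
Every group of multiplicative type over $L$ is the base change of one over $K$. If $A$ is such a group over $K$, then
\begin{enumerate}
\item $\HH^i(K,A)\to\HH^i(L,A)$ is an isomorphism for all $i\ge1$;
\item $A(L)=A(K)\cdot A(L)^n$ for all $n\ge 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
These groups are determined by their Galois modules of characters, which gives the first claim. Let $\widehat A$ be the character module of $A$. The Galois module
\[
V=A(\Lb)/A(\Kb)=\Hom(\widehat A,\Lb^\times/\Kb^\times)
\]
is uniquely divisible, so it has no higher cohomology. The group $\HH^0(K,V)$ is divisible, while $\HH^1(K,A)$ has finite exponent. Hence the boundary map between them is zero. The long exact sequence now gives (1), and shows that $A(L)/A(K)\cong \HH^0(K,V)$ is divisible. This is (2).
\end{proof}

\begin{corollary}\label{cor:brauer}
The map $\Br(K)\to\Br(L)$ is an isomorphism, and it preserves the index.
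\end{corollary}

\begin{proof}
Apply the lemma to $\mathbb{G}_m$ over each finite extension $K'/K$. It shows that $K'$ splits a given class if and only if $L\otimes_KK'$ does.
\end{proof}

\section{Descent along a Galois Equivalence}
\label{sec:descent}

\subsection{Objects of Gerbes}

By an \emph{affine gerbe with group $H$} we mean an algebraic gerbe $\m G$ of finite type over $K$ with $\m G_{\Kb}\cong BH$, where $H$ is an algebraic group over $\Kb$. The main example is the quotient stack $[X/G]$ of a homogeneous space. Its objects are the $G$-torsors equipped with an equivariant map to $X$, and $H$ is a geometric stabilizer.

The next proof uses the classical reduction to normalizers of maximal tori; compare \cite{Springer} and \cite{CGR}.

\begin{proposition}\label{prop:gerbe}
For every affine gerbe $\m G$ over $K$, the functor $\m G(K)\to\m G(L)$ is essentially surjective.
\end{proposition}

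\begin{proof}
Suppose first that $H$ is finite. Then $\m G$ corresponds to an extension of $\Gamma_K$ by $H$, and $\m G(K)$ is the groupoid of its splittings. The gerbe $\m G_L$ corresponds to the pullback of this extension along $\Gamma_L\cong\Gamma_K$. So the functor is an equivalence.

Suppose next that $H$ is connected and commutative. Then $\m G$ is banded by a $K$-group $C$ which is the product of a torus and a vector group. By Lemma \ref{lem:mult}, the groups $\HH^1$ and $\HH^2$ of $C$ are the same over $K$ and over $L$. If $\m G(L)$ is nonempty, the statement for $\HH^2$ gives $\m G\cong BC$, and the statement for $\HH^1$ gives the claim.

Now let $N$ be the identity component of $H$, or the derived group of $H$ if $H$ is connected. It defines a normal subgroup of the inertia of $\m G$, so we may form the rigidification $\m G\to\m G'$ along it \cite[Appendix A]{AOV}. Here $\m G'$ is an affine gerbe with group $H/N$, and the fiber over any $K$-object of $\m G'$ is an affine gerbe with group $N$. Assume that the claim holds for the groups $N$ and $H/N$. Given $y\in\m G(L)$, its image in $\m G'(L)$ comes from an object $z\in\m G'(K)$. Then $y$ is an $L$-object of the fiber over $z$, so it descends to $K$. By induction, the claim holds whenever $H^0$ is solvable.

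In general, let $\m G''$ be the stack of pairs $(y,T)$, where $y$ is an object of $\m G$ and $T$ is a maximal torus of $\Aut(y)$. Maximal tori are locally conjugate, so $\m G''$ is an affine gerbe, and its group is the normalizer of a maximal torus of $H$. The identity component of this normalizer is a Cartan subgroup, hence is nilpotent. Every $y\in\m G(L)$ lifts to $\m G''(L)$, because the $L$-group $\Aut(y)$ has a maximal torus defined over $L$. The lift descends to $K$ by the solvable case, and therefore so does $y$.
\end{proof}

\subsection{Reduction to Simply Connected Groups}

\begin{definition}
An algebraic group $G$ over $K$ is \emph{good} (for $L/K$) if every $G$-torsor over $K$ which has an $L$-point has a $K$-point.
\end{definition}

Tori are good by Lemma \ref{lem:mult}, and a product of good groups is good.

\begin{proposition}\label{prop:hom}
Let $X$ be a homogeneous space of a good group $G$. If $X(L)\ne\emptyset$ then $X(K)\ne\emptyset$.
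\end{proposition}

\begin{proof}
An $L$-point of $X$ gives an object of $[X/G](L)$ whose underlying torsor is trivial. By Proposition \ref{prop:gerbe} it descends to a $G$-torsor $P$ over $K$ with a map $P\to X$. Since $P_L$ is trivial and $G$ is good, $P$ has a $K$-point, and so does $X$.
\end{proof}

For an algebraic group $G$, let $G^{\simc}$ be the simply connected cover of the derived group of $G^0/R_u(G)$. We have
\[
G^{\simc}\cong\prod_i R_{K_i/K}(G_i),
\]
where the $K_i/K$ are finite and the $G_i$ are absolutely almost simple and simply connected. We call the $G_i$ the \emph{simple factors} of $G$.

\begin{proposition}\label{prop:reduction}
If $G^{\simc}$ is good then $G$ is good. This is the case if each simple factor $G_i$ is good for $(L\otimes_KK_i)/K_i$.
\end{proposition}

\begin{proof}
Let $P$ be a $G$-torsor with an $L$-point. The image of this point in the finite $K$-scheme $P/G^0$ is rational, since $K$ is algebraically closed in $L$. The fiber over it is a $G^0$-torsor with an $L$-point. So we may assume that $G$ is connected.

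Let $Z$ be the connected center of $G/R_u(G)$. Then $P/R_u(G)$ is a homogeneous space of the good group $G^{\simc}\times Z$, and it has a $K$-point by Proposition \ref{prop:hom}. The fiber of $P$ over this point is a torsor under a unipotent group, hence is trivial. The last assertion is Shapiro's lemma.
\end{proof}

\section{Torsors}
\label{sec:torsors}

\subsection{Pairs of Involutions}

Let $G$ be a connected semisimple group with adjoint quotient $G_{\ad}$. For a $G$-torsor $P$ we write ${}^PG=\Aut_G(P)$, and ${}^PG_{\ad}$ for its adjoint quotient. For $a\in G_{\ad}(K)$ let $C_G(a)\subseteq G$ be the preimage of the centralizer of $a$. If $a\ne1$ then $\dim C_G(a)<\dim G$.

\begin{proposition}\label{prop:dihedral}
Let $P$ be a $G$-torsor with $P(L)\ne\emptyset$. Suppose that there are elements $a\in G_{\ad}(K)$ and $b\in{}^PG_{\ad}(K)$ of order $2$ such that $C_G(a)$ and $C_{{}^PG}(b)$ are good. Then $P(K)\ne\emptyset$.
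\end{proposition}

\begin{proof}
A point $x\in P(L)$ identifies ${}^PG$ with $G$ over $L$, and turns $b$ into an element $b_x\in G_{\ad}(L)$. By changing $x$ we may replace $b_x$ by any of its conjugates under $G(L)$.

We first arrange that $ab_x$ is semisimple. Let $ab_x=su$ be the Jordan decomposition in $G_{\ad}(L)$. Conjugation by $a$ inverts $ab_x$, so it inverts both $s$ and $u$. Let $v$ be the unique unipotent square root of $u$. It commutes with $s$, it is inverted by $a$, and it lifts to $G(L)$ because it is unipotent. We have
\[
vb_xv^{-1}=v\,asu\,v^{-1}=a\,v^{-1}su\,v^{-1}=as .
\]
So we may assume that $b_x=as$.

The Zariski closure of the group generated by $s$ is of multiplicative type, and is inverted by $a$. By Lemma \ref{lem:mult} it is the base change $A_L$ of a $K$-group $A$. Form the $K$-group
\[
M=A\rtimes\langle\iota\rangle,
\]
where $\iota$ has order $2$ and acts on $A$ by inversion. There is a homomorphism $\rho\colon M_L\to (G_{\ad})_L$ which is the inclusion on $A_L$ and sends $\iota$ to $a$. It satisfies $\rho(\iota s)=b_x$.

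Next we make $s$ rational. Let $n$ be the order of the center $Z$ of $G$. Every $n$-th power in $G_{\ad}(L)$ lifts to $G(L)$, since $n$ kills $\HH^1(L,Z)$. By Lemma \ref{lem:mult} we can write $s=s_0t^{2n}$ with $s_0\in A(K)$ and $t\in A(L)$. In $M(L)$ we have
\[
t^n(\iota s)t^{-n}=\iota\, st^{-2n}=\iota s_0 .
\]
After changing $x$ once more, we therefore have
\begin{equation}\label{eq:rho}
a=\rho(\iota),\qquad b_x=\rho(\iota s_0),\qquad\text{with }\ \iota,\ \iota s_0\in M(K).
\end{equation}

We now descend $\rho$. The group $M$ is linearly reductive. By a theorem of Brion \cite[Theorem 2]{Brion}, extending results of Grothendieck and Demazure, the functor of homomorphisms $M\to G_{\ad}$ is represented by a smooth $K$-scheme in which every conjugation orbit is open. Let $Y$ be the connected component containing the $L$-point $\rho$. It is geometrically connected, because $K$ is algebraically closed in $L$. Thus $Y$ is a homogeneous space of $G$. An object of the gerbe $[Y/G]$ is a $G$-torsor $Q$ together with a homomorphism $M\to{}^QG_{\ad}$ that lies locally in $Y$.

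By Proposition \ref{prop:gerbe}, there is such an object $(Q,\rho_0)$ over $K$ which becomes isomorphic to $(G,\rho)$ over $L$. Here $G$ also denotes the trivial torsor. Put
\[
a_0=\rho_0(\iota),\qquad b_0=\rho_0(\iota s_0),
\]
two elements of ${}^QG_{\ad}(K)$. Consider the $K$-schemes
\[
\Isom\big((G,a),(Q,a_0)\big)\qquad\text{and}\qquad \Isom\big((P,b),(Q,b_0)\big)
\]
of isomorphisms of $G$-torsors which match the marked elements. Both have $L$-points, by \eqref{eq:rho}. They are torsors under $C_G(a)$ and $C_{{}^PG}(b)$ respectively, so by hypothesis both have $K$-points. Hence $P\cong Q\cong G$ over $K$.
\end{proof}

\subsection{Torsors over \texorpdfstring{$p$}{p}-Special Fields}

\begin{theorem}\label{thm:two}
If $K$ is $2$-special then every algebraic group over $K$ is good.
\end{theorem}

\begin{proof}
We use induction on $\dim G$. By Proposition \ref{prop:reduction} we may assume that $G$ is connected, semisimple and nontrivial. Let $P$ be a $G$-torsor with an $L$-point.

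Choose a maximal $K$-torus $T$ of $G_{\ad}$. The pro-$2$ group $\Gamma_K$ acts on the nonzero $\FF_2$-vector space $T[2](\Kb)$, so it fixes a nonzero vector. This is an element $a\in G_{\ad}(K)$ of order $2$. In the same way we find $b\in{}^PG_{\ad}(K)$ of order $2$. The groups $C_G(a)$ and $C_{{}^PG}(b)$ have smaller dimension than $G$, so they are good. Proposition \ref{prop:dihedral} gives $P(K)\neq\emptyset$.
\end{proof}

For odd $p$ few groups have nontrivial torsors over a $p$-special field. The main family can be handled over any field.

\begin{lemma}\label{lem:SL}
For every central simple $K$-algebra $D$, the group $\SL_1(D)$ is good.
\end{lemma}

\begin{proof}
For a field $F\supseteq K$ we have $\HH^1(F,\SL_1(D))=F^\times/\Nrd(D_F^\times)$. The group $\Nrd(D_F^\times)$ is generated by the norms from the finite extensions of $F$ which split $D$ \cite[Section 2.6]{GS}. Let $n=\deg D$.

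A finite extension of $L$ which splits $D$ has the form $L'=L\otimes_KK'$, where $K'$ splits $D$ by Corollary \ref{cor:brauer}. By Lemma \ref{lem:mult} we have $L'^\times=K'^\times\cdot (L'^\times)^n$. Taking norms, we get
\[
\Nrd(D_L^\times)=\Nrd(D^\times)\cdot (L^\times)^n .
\]
Suppose that $\lambda\in K^\times$ equals $\lambda_0\nu^n$ with $\lambda_0\in\Nrd(D^\times)$ and $\nu\in L^\times$. Then $\nu$ is algebraic over $K$, so $\nu\in K^\times$ and $\lambda=\lambda_0\Nrd(\nu)$ is a reduced norm over $K$.
\end{proof}

We recall the primes which occur in the degrees of splitting fields of simple groups; see \cite[Section 2.2]{Serre} and \cite[Table 1]{DG}. Let $p$ be odd. Over a $p$-special field, an absolutely almost simple group is split unless it is of inner type $A$, or its type appears in the list
\begin{equation}\label{eq:list}
p=3:\quad {}^3D_4,\ F_4,\ E_6,\ E_7,\ E_8;\qquad\qquad p=5:\quad E_8 .
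\end{equation}

\begin{proposition}\label{prop:odd}
Let $p$ be odd and let $K$ be $p$-special. If no simple factor of $G$ appears in \eqref{eq:list} for the prime $p$, then $G$ is good.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:reduction} and Lemma \ref{lem:SL}, we may assume that $G$ is absolutely almost simple, simply connected, and not of inner type $A$. Let $P$ be a $G$-torsor. Both $G$ and ${}^PG$ are split. If $B$ is a Borel subgroup of $G$, then $P/B$ is the variety of Borel subgroups of ${}^PG$, so it has a rational point. Thus $P$ comes from $\HH^1(K,B)$, which is trivial.
\end{proof}

\subsection{Classical and Quasi-Split Groups}

An absolutely almost simple, simply connected group $G$ has a Rost invariant
\[
r\colon \HH^1(F,G)\to\HH^3(F,\QQ/\ZZ(2)),
\]
which is functorial in the field $F\supseteq K$. Its kernel is known to be trivial in the following cases:
\begin{enumerate}
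\item[(a)] $G$ is quasi-split, of type $G_2$, $F_4$, $E_6$, $E_7$ or trialitarian $D_4$ (see \cite{Garibaldi});
\item[(b)] $G$ is split of type $E_8$, and $F$ is $3$-special \cite{Ch3} or $5$-special \cite{Ch5}.
\end{enumerate}

\begin{lemma}\label{lem:qs}
The group $G$ is good in case (a), and in case (b) with $F=K$.
\end{lemma}

\begin{proof}
The map $\HH^3(K,\QQ/\ZZ(2))\to\HH^3(L,\QQ/\ZZ(2))$ is an isomorphism. Hence a torsor with an $L$-point has trivial Rost invariant.
\end{proof}

To pass from zero-cycles to rational points we use a theorem of Black \cite{Black}, which builds on work of Bayer-Fluckiger and Lenstra \cite{BL}. It states that a torsor under a simply connected, absolutely almost simple group of classical type or of type $G_2$ is trivial if it has a zero-cycle of degree one. Thanks to Section \ref{sec:descent}, we need this only for torsors, and only for simply connected groups.

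\begin{theorem}\label{thm:classical}
Let $K$ be arbitrary. Suppose that every simple factor of $G$ is classical, or of type $G_2$, or quasi-split and not of type $E_8$. Then $G$ is good.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:reduction} and Lemma \ref{lem:qs}, we may assume that $G$ is simply connected and absolutely almost simple, of classical type or of type $G_2$. Let $P$ be a $G$-torsor with an $L$-point. For each prime $p$, the extension $(L\otimes_KK_p)/K_p$ is a Galois equivalence. So $P(K_p)\ne\emptyset$, by Theorem \ref{thm:two} if $p=2$ and by Proposition \ref{prop:odd} if $p$ is odd. Therefore $P$ has a zero-cycle of degree one, and Black's theorem applies.
\end{proof}

\section{Twisted Flag Varieties}
\label{sec:flags}

The variety of parabolic subgroups of a given type in a semisimple group has a rational point exactly when the type is allowed by the Tits index of the group. In this section we show that over a $p$-special field the Tits index does not change from $K$ to $L$, even for the groups in \eqref{eq:list}.

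\subsection{Exceptional Groups at the Primes 3 and 5}

The following list is part of the classification of De Clercq and Garibaldi \cite{DG}.

\begin{lemma}\label{lem:indices}
Let $G$ be an absolutely almost simple group over a $p$-special field.
\begin{enumerate}
\item If $p=3$ and $G$ has type ${}^3D_4$ or $F_4$, or if $p=5$ and $G$ has type $E_8$, then $G$ is anisotropic or quasi-split.
\item If $p=3$ and $G$ has type $E_7$, then $G$ is isotropic.
\item If $p=3$ and $G$ has type $E_8$, then $G$ is split, or anisotropic, or has anisotropic kernel of type $E_6$.
\item If $p=3$ and $G$ has type $E_6$, then $G$ is of inner type. It is split, or anisotropic, or has anisotropic kernel of type $2A_2$. In the last case its Tits class has index $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nontrivial irreducible rational representation of a finite $3$-group has even dimension. So a torus of rank $7$ over a $3$-special field is isotropic, which gives (2). For the rest, go through the tables of \cite{Tits66} and discard the anisotropic kernels which cannot occur by \eqref{eq:list} or by (2). For the Tits class in (4), see \cite[Section 6.4]{Tits71}.
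\end{proof}

We also use a theorem of Garibaldi, Petrov and Semenov \cite[Section 10]{GPS}. A group of type $E_8$ is the twist of the split group by a unique torsor class, so it has a Rost invariant.

\begin{theorem}[\cite{GPS}]\label{thm:GPS}
A group of type $E_8$ over a $3$-special field $F$ is isotropic if and only if its Rost invariant is a symbol (possibly zero) in $\HH^3(F,\mu_3^{\otimes2})$.
\end{theorem}

\subsection{Invariance of the Tits Index}

\begin{lemma}\label{lem:qsdescent}
Let $K$ be $p$-special and let $G$ be an absolutely almost simple group in the list \eqref{eq:list}. If $G_L$ is quasi-split then $G$ is quasi-split.
\end{lemma}

\begin{proof}
We may assume that $G$ is simply connected. It is the twist of its quasi-split inner form $G_0$ by a $(G_0)_{\ad}$-torsor $R$. Since $G_L$ has a Borel subgroup, $R_L$ reduces to a Borel subgroup of $(G_0)_{\ad}$. The maximal torus of this Borel subgroup is quasi-trivial, so $R_L$ is trivial. Now $R$ is a homogeneous space of $G_0$, which is good by Lemma \ref{lem:qs}. Hence $R$ is trivial by Proposition \ref{prop:hom}.
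\end{proof}

\begin{lemma}\label{lem:E8}
Let $K$ be $3$-special and let $G$ have type $E_8$. If $G_L$ is isotropic then $G$ is isotropic.
\end{lemma}

\begin{proof}
The mod $3$ Galois cohomology rings of $K$ and $L$ are isomorphic by restriction. So a class which is a symbol over $L$ is a symbol over $K$. Apply Theorem \ref{thm:GPS} over both fields.
\end{proof}

We deduce the case of $E_6$ from that of $E_8$, applied over a field of Laurent series. The last step of the proof is the usual specialization argument for fixed points, as in \cite{RY}.

\begin{lemma}\label{lem:E6}
Let $K$ be $3$-special and let $G$ have type $E_6$. If $G_L$ is isotropic then $G$ is isotropic.
\end{lemma}

\begin{proof}
We take $G$ simply connected. By Lemma \ref{lem:qsdescent} we may assume that $G_L$ is not split. Its Tits class then has index $3$ by Lemma \ref{lem:indices}. By Corollary \ref{cor:brauer}, the Tits class of $G$ is represented by a division algebra $D$ of degree $3$ over $K$.

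The split group of type $E_8$ contains a subgroup $(\SL_3\times E_6^{\simc})/\mu_3$ of maximal rank. Its center $\mu$ has order $3$, it is the connected centralizer of $\mu$, and its quotient by $\mu$ is $\PGL_3\times E_6^{\ad}$. The pair $(D,G)$ is given by a torsor under this quotient. After replacing $D$ by $D^{\mathrm{op}}$ if necessary, the boundary of this torsor in $\HH^2(K,\mu)$ vanishes. Lifting the torsor and twisting, we obtain a group $E$ of type $E_8$ over $K$ with subgroups
\[
\mu\subseteq H=(\SL_1(D)\times G)/\mu_3\subseteq E,
\]
where $H$ is the connected centralizer of $\mu$.

Let $F=K((t))$ and $F'=L((t))$. Their absolute Galois groups are compatible extensions of $\Gamma_K$ and $\Gamma_L$ by $\widehat{\ZZ}(1)$, so $F'/F$ is a Galois equivalence. Let $E_t$ be the twist of $E_F$ by the $\mu$-torsor $\spec F(t^{1/3})$, with $\mu$ acting by conjugation. Since $\mu$ centralizes $H$, the group $E_t$ contains $H_F$. Hence $E_t$ is isotropic over $F'$. Apply Lemma \ref{lem:E8} over the fixed field of a Sylow pro-$3$ subgroup of $\Gamma_F$. It shows that $E_t$ is isotropic over a finite extension $F_1/F$ of degree prime to $3$.

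Since $K$ is $3$-special, it contains the cube roots of unity, the residue field of $F_1$ is $K$, and the valuation of $t$ in $F_1$ is prime to $3$. So $F_2=F_1(t^{1/3})$ is a totally ramified Galois extension of $F_1$ with group $\mu(K)$. A proper parabolic subgroup of $E_t$ over $F_1$ is a $\mu$-equivariant map from $\spec F_2$ to a variety $Y$ of proper parabolic subgroups of $E$. As $Y$ is projective, this map specializes to a $K$-point of $Y$. This point is fixed by $\mu$, because $\mu$ acts trivially on the residue field of $F_2$. In other words, $\mu$ lies in a proper parabolic $K$-subgroup $R\subset E$.

Over $\Kb$, the cyclic group $\mu$ lies in a maximal torus $T$ of $R$, and $T\subseteq H$. The group $R$ is the parabolic subgroup attached to a nontrivial cocharacter of $T$. This cocharacter is not central in the semisimple group $H$, so $R\cap H$ is a proper parabolic subgroup of $H$. It is defined over $K$, so $H$ is isotropic. Since $\SL_1(D)$ is anisotropic, $G$ is isotropic.
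\end{proof}

\begin{theorem}\label{thm:tits}
Let $p$ be any prime and let $K$ be $p$-special. Every semisimple group over $K$ has the same Tits index over $K$ and over $L$. Consequently, a projective homogeneous space of a connected algebraic group which has an $L$-point has a $K$-point.
\end{theorem}

\begin{proof}
Passing to the simple factors, we may assume that $G$ is simply connected and absolutely almost simple. If $G$ is good, the claim follows from Proposition \ref{prop:hom}, applied to the varieties of parabolic subgroups. By Theorem \ref{thm:two} and Proposition \ref{prop:odd}, this leaves the groups in \eqref{eq:list}.

For the groups in Lemma \ref{lem:indices}(1), the claim is Lemma \ref{lem:qsdescent}. For $E_6$ and $E_8$ at $p=3$ there are three possible indices. They are distinguished by whether the group is split and whether it is isotropic. Both properties descend from $L$ to $K$, by Lemmas \ref{lem:qsdescent}, \ref{lem:E8} and \ref{lem:E6}.

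Finally, a group of type $E_7$ at $p=3$ is isotropic. Its semisimple anisotropic kernel has rank at most $6$, so it stays anisotropic over $L$ by the cases already treated. The Galois action on the Dynkin diagram is the same over both fields, and so the Tits index is unchanged.

For the last assertion, the radical of a connected group acts trivially on a projective homogeneous space. Such a space is therefore a variety of parabolic subgroups of a semisimple group.
\end{proof}

\section{Obstructions for Homogeneous Spaces}
\label{sec:obstructions}

\subsection{Rational Points and Zero-Cycles}

\begin{proof}[Proof of Theorem \ref{thmA}]
A rational point gives a birational section by Lemma \ref{lem:section}. Conversely, a birational section gives a Galois equivalence $L/K$ with $X(L)\ne\emptyset$. The group $G$ is good by Theorem \ref{thm:classical}, so $X(K)\ne\emptyset$ by Proposition \ref{prop:hom}.
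\end{proof}

\begin{proof}[Proof of Theorems \ref{thmB} and \ref{thmC}]
A closed point with residue field $K'$ splits \eqref{eq:seq} over $\Gamma_{K'}$. Hence $\bir(X)$ divides $\ind(X)$.

Conversely, suppose that \eqref{eq:seq} splits over an open subgroup $\Gamma_{K'}$. Let $p$ be any prime if $X$ is projective, and a prime allowed by Theorem \ref{thmC} otherwise. Restricting the splitting to a Sylow subgroup, we see that $X$ has a birational section over $K'_p$. So $X(L)\ne\emptyset$ for a Galois equivalence $L/K'_p$. It follows that $X(K'_p)\ne\emptyset$. In the projective case this is Theorem \ref{thm:tits}. In the other case it is Proposition \ref{prop:hom}, combined with Theorem \ref{thm:two} or Proposition \ref{prop:odd}.

Thus $X$ has a point over an extension of $K'$ of degree prime to $p$, and $v_p(\ind(X))\le v_p([K':K])$. Letting $K'$ vary, we get $v_p(\ind(X))\le v_p(\bir(X))$.
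\end{proof}

We record two consequences in which birational sections do not appear.

\begin{corollary}
Let $L/K$ be a Galois equivalence and let $G$ be an algebraic group over $K$. The map
\[
\HH^1(K,G)\to\HH^1(L,G)
\]
is surjective. It is bijective if $K$ is $p$-special for some $p\ne3,5$, or if all simple factors of $G$ are classical or of type $G_2$.
\end{corollary}

\begin{proof}
Surjectivity is Proposition \ref{prop:gerbe} for $BG$. For $G$-torsors $P$ and $Q$, the scheme $\Isom(P,Q)$ is a torsor under ${}^PG$. If $K$ is $p$-special with $p\neq 3,5$, this group is good by Theorem \ref{thm:two} and Proposition \ref{prop:odd}.

In the second case ${}^PG$ is good by Theorem \ref{thm:classical}, as long as its simple factors are again classical or of type $G_2$. This is automatic when $G$ is connected, or has no factor of type $D_4$. For a disconnected $G$ with a factor of type $D_4$, twisting can create triality, and the hypothesis is to be read as applying to all the twists ${}^PG$.
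\end{proof}

The second consequence is a Hasse principle, in the spirit of Scheiderer's theorem for fields of virtual cohomological dimension one \cite{Scheiderer}.

\begin{corollary}
Suppose that $\Gamma_K$ is the free profinite product of closed subgroups $\Gamma_{K_1},\dots,\Gamma_{K_r}$. Let $X$ be a homogeneous space of a connected group $G$, with $X(K_i)\ne\emptyset$ for all $i$. Then $X$ has a point over an extension of odd degree. It has a zero-cycle of degree one if it is projective, and a rational point if $G$ is as in Theorem \ref{thmA}.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:section}, the sequence \eqref{eq:seq} splits over each $\Gamma_{K_i}$. By the universal property of the free product it splits over $\Gamma_K$.
\end{proof}

\subsection{Application to Unit Spheres}
\label{subsec:spheres}

An arithmetic sphere is a homogeneous space of a special orthogonal group, so Theorem \ref{thmA} applies to it. In this case the dihedral groups can be written down, and there is no need to pass all the way to the generic point. The argument is elementary and independent of the previous sections. It is a geometric form of the relation between Witt rings and Galois groups in \cite{MS}.

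Let $K$ be an infinite field of characteristic $\ne2$, let $n\ge1$, and let $a_0,\dots,a_n\in K^\times$. On the sphere
\[
X:\ a_0x_0^2+\cdots+a_nx_n^2=1
\]
consider the partial sums $y_i=a_0x_0^2+\cdots+a_ix_i^2$. Let $U\subseteq X$ be the open subset where all the $x_i$ and all the $y_i$ are invertible. Put
\[
\Delta=\pi_1(U_{\Kb}),\qquad \Delta_2=\Delta^2[\Delta,\Delta],\qquad \Delta_3=\Delta_2^2[\Delta,\Delta_2].
\]
The quotient $\Delta/\Delta_3$ is a finite $2$-group of nilpotency class at most two.

\begin{theorem}
The following are equivalent.
\begin{enumerate}
\item The sphere $X$ has a rational point.
\item The relative \'etale homotopy type $\Et_{/K}(U)$ has a global section.
\item The surjection $\pi_1(U)/\Delta_3\to\Gamma_K$ splits.
\end{enumerate}
\end{theorem}

\begin{proof}
If $X$ has a rational point then it is a rational variety, so $U(K)\ne\emptyset$ and (2) holds. A global section of $\Et_{/K}(U)$ splits $\pi_1(U)\to\Gamma_K$, so (2) implies (3).

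Assume (3) and fix a splitting. The Kummer class of a unit on $U$ is a character $\pi_1(U)/\Delta_3\to\ZZ/2$. Let $[c_i]\in K^\times/(K^\times)^2$ be the pullback of $[y_i]$ along the splitting. Since $y_0=a_0x_0^2$ and $y_n=1$, we may take $c_0=a_0$ and $c_n=1$.

For $1\le i\le n$, the units $y_{i-1}/y_i$ and $a_ix_i^2/y_i$ add up to $1$. Pulling back the Steinberg relation from $\mathbb{P}^1\setminus\{0,1,\infty\}$ gives
\[
[y_{i-1}y_i]\cup[a_iy_i]=0\in\HH^2(U,\ZZ/2).
\]
The map $\HH^2(\pi_1(U),\ZZ/2)\to\HH^2(U,\ZZ/2)$ is injective. So this pair of characters lifts to a homomorphism from $\pi_1(U)$ to the dihedral group of order $8$, viewed as the group of unitriangular $3\times3$ matrices over $\FF_2$. Any such homomorphism kills $\Delta_3$. Composing it with the splitting, we obtain
\[
[c_{i-1}c_i]\cup[a_ic_i]=0\in\HH^2(K,\ZZ/2).
\]
This says that the binary form $\langle c_{i-1},a_i\rangle$ represents $c_i$. By induction on $i$, the form $\langle a_0,\dots,a_i\rangle$ represents $c_i$. For $i=n$ we get a rational point of $X$.
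\end{proof}

\subsection{The Role of the Hypotheses}

\begin{remark}\label{rem:local}
One cannot avoid passing to open subsets. Over $K=\CC(s,t)$ the sphere
\[
sx_0^2+tx_1^2-stx_2^2=1
\]
has no rational point, because the form $\langle1,-s,-t,st\rangle$ is anisotropic. It is geometrically simply connected, so its obstruction classes lie in Galois cohomology of degree at least $3$. They all vanish, since $K$ has cohomological dimension $2$.
\end{remark}

\begin{remark}\label{rem:hom}
Homogeneity cannot be weakened to geometric rationality. If $K$ has cohomological dimension $1$ then $\Gamma_K$ is projective, so every variety over $K$ has a birational section. Colliot-Th\'el\`ene and Madore \cite{CM} constructed such a field, of characteristic $0$, and a quartic del Pezzo surface over it with no zero-cycle of degree one. The index of this surface divides $4$, so it has no point of odd degree.

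It is also necessary that the group be linear. The field $\CC((t))$ has cohomological dimension $1$, and there are curves of genus one and index $2$ over it.
\end{remark}

\end{document}
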